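\documentclass{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{construction}[equation]{Construction}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}

\title{Betti tables of Veronese rings in positive characteristic}
\author{Claude}
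\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Booms-Peot, Erman and Yang conjectured that, for $r\geq 7$, the Betti table
of the $d$-uple embedding of $\PP^r$ depends on the characteristic for all
large $d$, and that the number of primes at which it changes is unbounded.
We prove both conjectures, already for $r\geq 3$. In fact, for every prime
$p$, the proportion of entries in rows $1,\dots,r-1$ that are strictly larger
in characteristic $p$ than in characteristic zero tends to $1$ as $d$ grows.
The construction also gives, for every $p$, a smooth connected curve in
$\PP^3$ over $\overline{\FF}_p$ that has no embedded lift to characteristic
zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=\ZZ[x_0,\dots,x_r]$ and $N_d=\rank S_d=\binom{d+r}{r}$. For a field
$\ell$, write $\beta^\ell_{i,j}(r,d)$ for the graded Betti numbers of the
Veronese ring $\bigoplus_{a\ge0}S_{ad}\otimes\ell$ over the polynomial ring
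$\Sym(S_d\otimes\ell)$. \emph{Row $q$} of the Betti table consists of the
numbers $\beta^\ell_{i,i+q}(r,d)$ with $0\le i\le N_d$. Call a prime $p$
\emph{exceptional} for $(r,d)$ if the tables over $\FF_p$ and over $\QQ$
differ.

Fix $r\geq3$ and a prime $p$. Theorem~\ref{thm:main} shows that $p$ is
exceptional for $(r,d)$ for all large $d$. Moreover, in each of the rows
$1,\dots,r-1$, all but $O(d^{r-1})$ of the roughly $d^r/r!$ entries are
strictly larger over $\FF_p$ than over $\QQ$.

The known results on the shape of these tables for large $d$ give no hint of
this. L.~Ein and R.~Lazarsfeld~\cite{EL12} proved that almost all entries in
rows $1,\dots,r$ are non-zero, and their later proof with
D.~Erman~\cite{EEL16} gives the same ranges over every field. Dependence on
the characteristic has mostly been studied for $d=2$.
J.~Andersen~\cite{And92} showed that $5$ is exceptional for $(6,2)$, after
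M.~Hashimoto~\cite{Has90} had found a similar phenomenon for generic
determinantal ideals. The syzygies for $d=2$ contain the homology of matching
complexes~\cite{RR00}, in which S.~Bouc~\cite{Bou92} found $3$-torsion and
J.~Jonsson~\cite{Jon10} found torsion of orders $5$, $7$, $11$ and $13$. In
these examples larger primes require more variables.

C.~Booms-Peot, D.~Erman and J.~Yang~\cite{BEY22} studied the same question for
Stanley--Reisner ideals of random flag complexes. With these as a model, they
conjectured that for fixed $r\geq7$ exceptional primes exist for all large
$d$, and that their number is unbounded; see Conjecture~\ref{conj:BEY}.
Corollary~\ref{cor:BEY} proves both statements for $r\ge3$.

Our plan resembles that of G.~Caviglia and M.~Kummini~\cite{CK14}, who showed that
Betti tables of $p$-Borel-fixed ideals can depend on the field. They begin
with an ideal that has no symmetry but is known to depend on the
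characteristic, and modify it in stages. Each stage adjoins a form whose degree
exceeds a regularity bound for the stage before. The earlier ideal can then
still be read from a region of the graded data of the later one. We use four
such scales, $\delta\ll m\ll b\ll d$. We begin with a configuration of lines
in $\PP^3$ that exists in characteristic $p$ but not in characteristic zero.
We pass to a surface of degree $\delta$, then to a curve of degree $m\delta$
on it, then to the section of that curve by a form of degree $b$, and finally
to a Koszul cycle for the $d$-th Veronese ring. Since our ideals are not
monomial, the arguments that recover each stage from the next are geometric,
and the degrees need not be powers of $p$.

The curve obtained on the way is smooth and connected, and does not lift to a
curve in $\PP^3$ in characteristic zero. R.~Vakil~\cite{Vak06} obtained such
curves in projective spaces of larger dimension, also starting from incidence
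configurations. We know of no earlier example in $\PP^3$;
see~\cite[\S22]{Har10} for the lifting problem.

Several other ingredients have earlier sources. Obstructing a lift by an
elementary abelian subgroup of a projective linear group goes back to
J.-P.~Serre~\cite{Ser61}. The link between syzygies and points that impose
dependent conditions comes from C.~Voisin~\cite{Voi02} and from~\cite{EL15}.
Koszul cycles made from the multiples of one form appear in the appendix
to~\cite{Gre84}, and their products in~\cite{BCR11}. Syzygies are detected on
subvarieties in~\cite{OP01,EL12}, and modulo pure powers in~\cite{EEL16}.

\section{Preliminaries}

This section explains how a curve that does not lift produces torsion in
Koszul homology, and describes the lines from which such a curve will be
built.

\begin{notation}\label{not:lift}
Fix a prime $p$. Let $\Bbbk=\overline{\FF}_p$ and let $W$ be its ring of Witt
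vectors. The letter $R$ always denotes the ring of integers in a finite
extension $\KK$ of $W[1/p]$. It is a complete discrete valuation ring with
residue field $\Bbbk$, and $\pi$ denotes a uniformizer. A \emph{lift} of a
closed subscheme of $\PP^3_\Bbbk$ is an $R$-flat closed subscheme of
$\PP^3_R$, for some $R$, that has it as special fibre.
\end{notation}

We use the following standard fact: if $p$ is not nilpotent in the local ring
of a $W$-scheme of finite type at a $\Bbbk$-point, then that point extends to
an $R$-point for some $R$.

If $V$ is a free module of elements of an algebra $A$, the Koszul complex
$\bigwedge V\otimes A$ is a differential graded algebra. We write
$\langle v\rangle$ for $v\in V$ viewed as an exterior generator, so that
$\partial\langle v\rangle=v$. Let $K_{i,q}(r,d)$ be the homology of
\[
\textstyle\bigwedge^{i+1}S_d\otimes S_{(q-1)d}\longrightarrow
\bigwedge^{i}S_d\otimes S_{qd}\longrightarrow
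\bigwedge^{i-1}S_d\otimes S_{(q+1)d}.
\]
After tensoring with $\ell$, this complex computes $\beta^\ell_{i,i+q}(r,d)$.
Writing $M[p]$ for the subgroup of $M$ killed by $p$, the universal
coefficient theorem gives
\begin{equation}\label{eq:uct}
\beta^{\FF_p}_{i,i+q}(r,d)-\beta^{\QQ}_{i,i+q}(r,d)
=\dim_{\FF_p}K_{i,q}(r,d)[p]+\dim_{\FF_p}K_{i-1,q+1}(r,d)[p].
\end{equation}

\begin{definition}
Identify $\mathbb A^3$ with the chart $x_0\ne0$ of $\PP^3$. A finite set
$Z\subset\mathbb A^3(\Bbbk)$ is \emph{$b$-independent in characteristic zero}
if, whenever its points are extended to $R$-points, the resulting subset of
$\mathbb A^3(\KK)$ imposes independent conditions on polynomials of degree at
most $b$.
\end{definition}

\begin{lemma}\label{lem:torsion}
Let $A=W[x_1,x_2,x_3]$ and $h\in A$. Suppose that $Z=\{z_1,\dots,z_n\}$ is
$b$-independent in characteristic zero. Then there are an integer $a\geq0$ and
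elements $\theta,\theta_f\in\bigwedge^n_WA$, where $f$ runs over the monomials
of degree at most $b$, such that $\theta$ has non-zero image in
$\bigwedge^n(\Bbbk^Z)$ and
\[
p^a\,h\,\partial\theta=\sum_f f\,\partial\theta_f
\quad\text{in }\textstyle\bigwedge^{n-1}_WA\otimes_W A .
\]
\end{lemma}

\begin{proof}
Let $P=A^{\otimes n}$ be the coordinate ring of $n$-tuples $(X_1,\dots,X_n)$
of points. Let $J\subseteq P$ be the ideal of $n\times n$ minors of the matrix
$(f(X_\alpha))_{\alpha,f}$. By hypothesis the point $z=(z_1,\dots,z_n)$ does
not extend to an $R$-point of $\operatorname{Spec}P/J$. Hence $p^au\in J$ for
some $a$ and some $u\in P$ with $u(z)\neq0$ in $\Bbbk$. After multiplying $u$
by a suitable polynomial, we may assume that it vanishes at every other
permutation of $z$. By Cramer's rule there are $u_f\in P$ with
\[
p^a\,u\,h(X_\alpha)=\sum_f u_f\,f(X_\alpha)\qquad(1\le\alpha\le n).
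\]
This system still holds if one permutation of $X_1,\dots,X_n$ is applied to
$u$ and to all the $u_f$. It therefore holds for the alternating sums of $u$
and of the $u_f$ over the symmetric group.

The map $a_1\wedge\dots\wedge a_n\mapsto\det(a_j(X_\alpha))$ identifies
$\bigwedge^nA$ with the module of such alternating sums. Let $\theta$ and
$\theta_f$ correspond to those of $u$ and $u_f$. Then $\theta(z)=u(z)\ne0$,
which is the first assertion. Embed $\bigwedge^{n-1}A\otimes A$ in $P$ in the
same way, evaluating the last factor at $X_n$. By Laplace expansion,
$h\,\partial\theta$ maps to $(-1)^{n-1}\theta\, h(X_n)$, and likewise for
$f\,\partial\theta_f$. The equation with $\alpha=n$ is thus the second
assertion.
\end{proof}

The next proposition is our counterpart of the step in~\cite{CK14} that adjoins
a high power of a variable. After a form of large degree is added to the ideal
of a curve, the low degrees still determine the curve, even in a lift.

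\begin{proposition}\label{prop:points}
Let $C\subset\PP^3_\Bbbk$ be a smooth connected curve of degree $e$ and genus
$g\geq1$. There is an integer $b_0\geq\reg I_C$ with the following property.
Let $G$ be a form of degree $b\geq b_0$ that cuts out on $C$ a reduced finite
set $Z\subset\mathbb A^3$. If $C$ has no lift, then $Z$ is $b$-independent in
characteristic zero.
\end{proposition}

\begin{proof}
Put $\rho=\reg I_C$. For $i\geq\rho$, forms of degree $i$ surject onto
$H^0(\OO_C(i))$, and $H^1(\OO_C(i))=0$. Choose $s\geq1$ with
$\binom{s+2}{2}>es+3g-3$, and set
\[
j=s^4+3g+e^2,\qquad b_0=\rho+s^4j+1 .
\]
Let $n=eb=|Z|$. Suppose that $R$-points $Z'=\{z'_\alpha\}$ extending $Z$
impose dependent conditions. We will construct a lift of $C$.

There is $\xi\in R^n$, non-zero modulo $\pi$, with
$\sum\xi_\alpha f(z'_\alpha)=0$ for all $f$ of degree at most $b$. Consider
the sequence
\[
0\longrightarrow\OO_C\xrightarrow{\ G\ }\OO_C(b)\longrightarrow\OO_Z
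\longrightarrow0 .
\]
It shows that the reduction of $\xi$ is a functional on $H^1(\OO_C)$. By Serre
duality its coordinates are the residues of $x_0^b\,\omega/G$ at the points of
$Z$, for a non-zero regular differential $\omega$ on $C$. So at most $2g-2$ of
the $\xi_\alpha$ are zero.

Let $h'$ be the Hilbert function of $Z'$ over $\KK$. The images in $\KK^n$ of
the polynomials of degree at most $i$ and at most $b-i$ are orthogonal for the
diagonal form with entries $\xi_\alpha$. Hence $h'(i)+h'(b-i)\le n+2g-2$. For
$1\le i\le b-\rho$, the space $H^0(\OO_C(b-i))$ injects into $\Bbbk^Z$, so
$h'(b-i)\geq e(b-i)+1-g$ by semicontinuity. Therefore
\begin{equation}\label{eq:hilb}
h'(i)\le ei+3g-3\qquad(1\le i\le b-\rho).
\end{equation}

Take $i=s$. The forms of degree $s$ vanishing on $Z'$ span a space of
dimension greater than $\binom{s+3}{3}-\binom{s+2}{2}=\binom{s+2}{3}$, so they
have no common factor. Two general ones define a curve of degree $s^2$. After
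enlarging $R$, this curve has a geometrically integral component $D$, of
degree $e'\le s^2$, that contains at least $eb/s^2>s^2j$ points of $Z'$. By
B\'ezout's theorem every form of degree $j$ vanishing on $Z'$ vanishes on $D$.
A general plane section of $D$ consists of $e'$ points, so the Hilbert function
of $D$ in degree $j$ is at least $\sum_{i=0}^j\min(i+1,e')\geq e'j-s^4$. Now
\eqref{eq:hilb} gives $e'j-s^4\le ej+3g-3$, whence $e'\le e$.

Let $\mathcal D$ be the closure of $D$ in $\PP^3_R$. The cycle of its special
fibre has degree $e'\le e$ and passes through more than $e^2$ points of $C$.
It therefore contains $C$, and so equals $C$ with multiplicity one. In
particular the normalization $\mathcal D^\nu\to\mathcal D$ is an isomorphism
at the generic point of $C$. The special fibre of $\mathcal D^\nu$ is of pure
dimension one and has no embedded points. Hence it is integral, and finite and
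birational over the smooth curve $C$, so it is isomorphic to $C$. By
Nakayama's lemma $\mathcal D^\nu\to\PP^3_R$ is a closed immersion, and this is
a lift of $C$.
\end{proof}

\subsection*{Lines and curves in $\PP^3$}
Call a finite union of lines $\Gamma\subset\PP^3_\Bbbk$ a \emph{frame} if every
point that lies on two of its lines lies on exactly three, and these three are
not coplanar. Such points are the \emph{vertices} of $\Gamma$.

\begin{lemma}\label{lem:frame}
There is a frame $\Gamma$ whose lines cannot be lifted in such a way that the
three lines through each vertex remain concurrent.
\end{lemma}

\begin{proof}
Let $\FF\subset\Bbbk$ be the field with $p^3$ elements, with basis
$\omega_1,\omega_2,\omega_3$ over $\FF_p$. Choose six distinct points
$c_j,c_j'\in\PP^1(\Bbbk)$, $1\le j\le3$, such that for $j\neq k$ the
cross-ratio of $c_j,c_j',c_k,c_k'$ is not in $\FF$. On the quadric
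$Q=\PP^1\times\PP^1\subset\PP^3$ take the lines
\[
H_a=\{a\}\times\PP^1\quad(a\in\FF),\qquad
M_j=\PP^1\times\{c_j\},\qquad M_j'=\PP^1\times\{c_j'\}.
\]
For $a\in\FF$, let $T_{a,j}$ be the line joining $(a,c_j)$ to
$(a+\omega_j,c_j')$. It meets $Q$ transversally in these two points and
nowhere else. So each point where an $H_a$ meets an $M_j$ or an $M_j'$ lies on
exactly three of our lines, and they are not coplanar.

For $j\ne k$, the lines $T_{a,j}$ and $T_{a',k}$ are disjoint. Otherwise their
four points on $Q$ would lie on a curve of type $(1,1)$. Their second
coordinates are distinct and no three of their first coordinates agree, so this
curve would be the graph of a projectivity. That would put the cross-ratio of
$c_j,c_j',c_k,c_k'$ in $\FF$.

For fixed $j$, the joins of $(a,c_j)$ to $(a+\omega_j,c'_j)$, for
$a\in\PP^1(\Bbbk)$, form one ruling of a smooth quadric $Q_j$. A line on $Q_j$
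either is one of these joins or meets all of them. So the only lines chosen so
far that lie on $Q_j$ are $M_j$, $M_j'$ and the $T_{a,j}$. For $j=1,2,3$ in
turn, add a general line $M_j''$ of the other ruling of $Q_j$. It meets every
$T_{a,j}$ and none of the other lines. Finally add a general line through each
point $T_{a,j}\cap M_j''$. The result is a frame $\Gamma$.

Suppose that its lines can be lifted as in the statement. Denote the geometric
generic fibres by tildes; disjoint lines remain disjoint. The skew lines
$\tilde M_1,\tilde M_2,\tilde M_3$ lie on a smooth quadric. This quadric
contains every $\tilde H_a$, and hence every $\tilde M_j'$. The ruling to which
the $\tilde H_a$ belong identifies the six lines $\tilde M_j,\tilde M_j'$ with
a single $\PP^1$, on which the $\tilde H_a$ mark distinct points $\tilde a$.

The common transversals of $\tilde M_j,\tilde M_j',\tilde M_j''$ define a
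projectivity $\tilde M_j\to\tilde M_j'$, and so an element
$\sigma_j\in\mathrm{PGL}_2(\overline\KK)$. The line $\tilde T_{a,j}$ is such a
transversal, so $\sigma_j(\tilde a)=\widetilde{a+\omega_j}$. Since a
projectivity is determined by three points, the $\sigma_j$ generate a group
isomorphic to $(\ZZ/p)^3$. But in characteristic zero a finite abelian subgroup
of $\mathrm{PGL}_2$ is cyclic or has order four.
\end{proof}

We also need Halphen's bound, as proved by L.~Gruson and C.~Peskine.

\begin{proposition}[\cite{GP78}]\label{prop:halphen}
Over an algebraically closed field of characteristic zero, a smooth connected
curve in $\PP^3$ of degree $e>s(s-1)$ that lies on no surface of degree less
than $s$ has genus at most $1+\frac e2\left(s+\frac es-4\right)$.
\end{proposition}

\begin{conjecture}[\cite{BEY22}]\label{conj:BEY}
Let $r\geq7$.
\begin{enumerate}
\item For all $d\gg0$, some prime is exceptional for $(r,d)$.
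\item The number of primes that are exceptional for $(r,d)$ is unbounded as
$d\to\infty$.
\end{enumerate}
\end{conjecture}

\section{Construction}

We keep Notation~\ref{not:lift}. Each degree below is chosen to be large
compared with everything chosen before it.

\begin{construction}\label{con:main}
Input: a prime $p$ and an integer $r\geq3$.
\begin{enumerate}
\item Take a frame $\Gamma$ as in Lemma~\ref{lem:frame}. Let
$\mathcal J=\bigcap_L\mathcal I_L^2$, where $L$ runs over its lines.

\item\label{step:surface} Choose $\delta>\reg\mathcal J$ and a general form
$F_0\in H^0(\mathcal J(\delta))$. Let $X$ be the surface $F_0=0$ and
$\varphi\colon\tilde X\to X$ its normalization.

\item\label{step:curve} Choose $m>\delta^3$, large enough for
Lemma~\ref{lem:choices} below. Let $\tilde C$ be a general member of the
complete linear system $|\varphi^*\OO_X(m)|$, and let $C=\varphi(\tilde C)$.

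\item\label{step:points} Choose $b\geq b_0$, with $b_0$ as in
Proposition~\ref{prop:points}. Let $Z$ be the section of $C$ by a general form
$G$ of degree $b$. Choose coordinates such that the plane $x_0=0$ misses $Z$
and the line $x_0=x_1=0$ misses $C$.
\end{enumerate}
Output: a curve $C\subset\PP^3_\Bbbk$ and a reduced finite set $Z\subset C$.
\end{construction}

\begin{theorem}\label{thm:main}
Let $p$ be a prime and $r\geq3$.
\begin{enumerate}
\item\label{thm:curve} The curve $C$ is smooth and connected, and has no lift.
\item\label{thm:betti} There is a constant $c$ such that, for all $d\gg0$, the
group $K_{i,q}(r,d)$ has an element of order $p$ whenever
\[
2\le q\le r-1\qquad\text{and}\qquad c\,d^{\,q-1}\le i\le N_d-c\,d^{\,r-q+1}.
\]
For these $i$ and $q$, both $\beta_{i,i+q}(r,d)$ and $\beta_{i+1,i+q}(r,d)$
are strictly larger over $\FF_p$ than over $\QQ$.
\end{enumerate}
\end{theorem}

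It matters in Step~\eqref{step:curve} that the linear system is taken on
$\tilde X$. A hypersurface section of $X$ would be a complete intersection, and
would lift. The curve $C$ crosses the double lines of $X$ on one sheet at a
time, and we will see that these crossings prevent the double lines from being
smoothed. We prove two lemmas before the theorem. For a line $L$ of $\Gamma$,
let $L^\circ\subset L$ be the open set where the tangent cone of $X$ is a pair
of distinct planes.

\begin{lemma}\label{lem:choices}
\leavevmode
\begin{enumerate}
\item\label{choices:surface} The surface $X$ is integral, its singular locus is
$\Gamma$, and each $L^\circ$ is non-empty. At each vertex there are formal
coordinates in which the three lines are the axes and the equation of $X$ is
$xyz$.
\item\label{choices:curve} For $m\gg0$, the curve $C$ is smooth and connected
of degree $e=m\delta$, and meets each $L^\circ$ in at least $m$ points. Its
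genus exceeds both $re+1$ and the bound of Proposition~\ref{prop:halphen} for
$s=\delta+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{choices:surface}: Since $\mathcal J(\delta-1)$ is globally generated,
the sections of $\mathcal J(\delta)$ embed $\PP^3\setminus\Gamma$. By Bertini's
theorems $X\setminus\Gamma$ is smooth and irreducible. Global generation also
shows that $L^\circ\neq\emptyset$.

At a vertex, take the three lines as axes. There
$\mathcal J=(xyz,x^2y^2,y^2z^2,z^2x^2)$. After scaling, the equation of $X$ is
$xyz+E$, where $E\in\mathcal J$ has order $\nu\geq4$. Write
\[
E=yzE_1+zxE_2+xyE_3,\qquad E_1\in(x,yz),\quad E_2\in(y,zx),\quad E_3\in(z,xy),
\]
with each $E_j$ of order at least $\nu-2$. The substitution
$(x,y,z)\mapsto(x-E_1,y-E_2,z-E_3)$ preserves the ideal of each axis and raises
$\nu$. Repeating it gives the required coordinates in the limit.

\eqref{choices:curve}: At a point of $L^\circ$, the equation of $X$ is a binary
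quadratic form, with unit discriminant, in the two equations of $L$. By
Hensel's lemma $X$ is formally a union of two smooth sheets there. So outside
the preimage of the finite set $\Gamma\setminus\bigcup L^\circ$, the surface
$\tilde X$ is smooth and $\varphi$ is unramified.

Let $H=\varphi^*\OO_X(1)$ and take $m$ so large that $mH$ is very ample. A
general $\tilde C$ avoids that preimage and is smooth and connected. It meets
each curve $\varphi^{-1}(L)$ in at least $m$ distinct points. The pairs of
distinct points with the same image under $\varphi$ form a family of dimension
at most one, and each pair imposes two conditions on $|mH|$. So $\tilde C$
contains no such pair, and $\varphi$ embeds it. The degree of $C$ is
$mH^2=m\delta$, and by adjunction its genus is $\frac12\delta m^2+O(m)$. The
bound in Proposition~\ref{prop:halphen} is
$\frac{\delta}{\delta+1}\cdot\frac12\delta m^2+O(m)$, which is smaller for
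large $m$.
\end{proof}

\begin{lemma}\label{lem:equising}
Let $\mathcal C\subset\PP^3_R$ be a lift of $C$. Let $F$ be a form of degree
$\delta$ over $R$ that reduces to $F_0$ and vanishes on $\mathcal C$. Then, in
suitable formal coordinates over $R$, the surface $F=0$ has equation $xy$ at
every closed point of every $L^\circ$, and equation $xyz$ at every vertex.
\end{lemma}

\begin{proof}
Fix $L$ and a closed point of $L^\circ$. Take an affine chart containing this
point and $C\cap L$, with coordinates $x,y,z$ over $R$ such that $L$ is
$x=y=\pi=0$. Let $f$ be the dehomogenization of $F$, and let $\Delta$ be the
scheme $f_x=f_y=0$.

Along $L^\circ$ the Hessian $f_{xx}f_{yy}-f_{xy}^2$ is a unit, also when $p=2$.
So there $\Delta$ is \'etale over the $z$-line over $R$, with special fibre
$L$. In particular a unique irreducible component $\Delta_0$ of $\Delta$ meets
$L^\circ$. In the completed local ring at a closed point $o\in L^\circ$, the
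restriction of $f$ to $\Delta$ is a power series $\psi(z)$, and $\psi$ is zero
modulo $\pi$. The difference $f-\psi(z)$ lies in the square of the ideal of
$\Delta$. Factoring it by Hensel's lemma, we get
\[
f=\psi(z)+x'y',
\]
where $x',y'$ generate the ideal of $\Delta$.

Suppose that $o\in C$. The lift $\mathcal C$ is smooth over $R$, so its
completed local ring at $o$ is a power series ring $R[[v]]$. As $C\ne L$, one
of $x',y'$, say $x'$, has non-zero image in $\Bbbk[[v]]$. It is not a unit, so
by Weierstrass preparation it vanishes at a $\overline\KK$-point of
$\mathcal C$ that specializes to $o$. Since $f$ vanishes on $\mathcal C$, the
$z$-coordinate $z_0$ of that point satisfies $\psi(z_0)=0$. Then $x'=y'=0$,
$z=z_0$ is a $\overline\KK$-solution of
\[
f=f_x=f_y=0
\]
that specializes to $o$. In this way we get at least $m$ distinct solutions.

If $f$ did not vanish identically on $\Delta_0$, all these solutions would be
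isolated. By B\'ezout's inequality there are at most $\delta^3<m$ isolated
solutions. Hence $f$ vanishes on $\Delta_0$. So $\psi=0$ and $f=x'y'$ at every
closed point of $L^\circ$ in the chart.

Let $\Sigma\subset\PP^3_R$ be the relative singular scheme of $F=0$, defined
locally by $f$ and its three partial derivatives. We have just shown that
$\Sigma$ is smooth over $R$, of relative dimension one, along each $L^\circ$.

Now let $o$ be a vertex. Suppose that $f=xyz+\pi^aE$ in formal coordinates at
$o$; by Lemma~\ref{lem:choices} this holds with $a=1$. Let $O$ be the
localization of $\widehat\OO_{\Sigma,o}$ at $(\pi,x,y)$. It is flat over the
local ring of $\Sigma$ at the generic point of one of the three lines, so $\pi$
is a non-zero-divisor on $O$. Also $O/\pi O=\Bbbk((z))$. The equations
$f_x=f_y=0$ give $x,y\in\pi^aO$. Then $f=0$ gives $\pi^aE\in\pi^{2a}O$, and so
$E\in\pi O$.

Thus the reduction of $E$ vanishes on the $z$-axis, and likewise on the other
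two axes. It therefore lies in $(yz,zx,xy)$. A change of coordinates that is
the identity modulo $\pi^a$ now replaces $a$ by $a+1$. In the limit $f=xyz$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{thm:curve}]
The curve is smooth and connected by Lemma~\ref{lem:choices}. Suppose that it
has a lift $\mathcal C$. The generic fibre of $\mathcal C$ is smooth and
geometrically connected, with the degree and genus of $C$. By
Proposition~\ref{prop:halphen} and Lemma~\ref{lem:choices}, some form $F$ of
degree $\delta$ over $R$, non-zero modulo $\pi$, vanishes on $\mathcal C$.
Since $X$ is integral and $\deg C>\delta^2$, it is the only surface of degree
$\delta$ containing $C$. We may therefore assume that $F$ reduces to $F_0$.

By Lemma~\ref{lem:equising}, the relative singular scheme $\Sigma$ is a smooth
$R$-curve along each $L^\circ$. At each vertex it is formally the union of the
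three coordinate axes over $R$. Let $\Sigma_L$ be the reduced irreducible
component of $\Sigma$ that contains $L$. It is flat over $R$, and the cycle of
its special fibre is a sum of distinct lines of $\Gamma$.

We claim that $L$ is the only such line. Consider the special fibre of the
normalization $\Sigma_L^\nu$. Its components map onto distinct lines, so two of
them could meet only above a vertex. Normalization commutes with completion and
separates the three axes, so they do not meet there either. On the other hand
this special fibre is connected, because $\Sigma_L^\nu$ is integral and proper
over the complete local ring $R$. This proves the claim.

So the generic fibre of $\Sigma_L$ has degree one, and $\Sigma_L$ is a line
lifting $L$. At each vertex the three lifted lines contain the $R$-point
$x=y=z=0$. This contradicts Lemma~\ref{lem:frame}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{thm:betti}]
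The statement on Betti numbers follows from the statement on $K_{i,q}(r,d)$
by~\eqref{eq:uct}. Since $W$ is flat over $\ZZ$, it suffices to find a non-zero
element of $K_{i,q}(r,d)\otimes W$ that is killed by a power of $p$. Put
$t=q-2$ and $n=|Z|$, and lift $G$ to a form in $W[x_0,\dots,x_3]$.

\emph{Choices independent of $d$.} The genus of $C$ exceeds $te+1$, so
$H^1(\OO_C(t))\neq0$. As $H^1(\OO_C(b+t))=0$, the coboundary map
$H^0(\OO_Z)\to H^1(\OO_C(t))$ of the sequence
\[
0\longrightarrow\OO_C(t)\xrightarrow{\ G\ }\OO_C(b+t)\longrightarrow\OO_Z
\longrightarrow0
\]
is onto. Choose $h\in A=W[x_1,x_2,x_3]$ whose restriction to $Z$ has non-zero
coboundary. For $f\in A$ put $\tilde f=x_0^{b+t}f(x_1/x_0,x_2/x_0,x_3/x_0)$.
The affine open sets $x_0\ne0$ and $Gx_1\neq0$ cover $C$, and the coboundary of
$h$ is represented, up to sign, by the \v Cech cocycle $\tilde h/G$. So if
$B_C$ is the homogeneous coordinate ring of $C$, then
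\begin{equation}\label{eq:cech}
\tilde h/G\notin B_C[1/x_0]+B_C[1/Gx_1].
\end{equation}
By part~\eqref{thm:curve} and Proposition~\ref{prop:points}, the set $Z$ is
$b$-independent in characteristic zero. Let $a,\theta,\theta_f$ be given by
Lemma~\ref{lem:torsion}.

\emph{Adding pure powers.} Let $d\gg0$, and set
\[
\bar S=W[x_0,\dots,x_r]/(x_4^d,\dots,x_{t+3}^d),\qquad V=\bar S_d,\qquad
\sigma=(x_4\cdots x_{t+3})^{d-1}.
\]
Here $t+3\le r$; if $t=0$ there are no relations and $\sigma=1$. The pure
powers form a regular sequence and are part of a basis of $S_d$. Hence
$K_{i,q}(r,d)\otimes W$ is the homology of $\bigwedge V\otimes\bar S$ at
$\bigwedge^iV\otimes\bar S_{qd}$.

Let $S'$ be the polynomial ring over $W$ in the $r+1-t$ variables other than
$x_4,\dots,x_{t+3}$. Let $V'=G\,S'_{d-b}$, and let $V''$ be the degree $d$ part
of the ideal $(x_4,\dots,x_{t+3})\bar S$. Then $V'\oplus V''$ is a direct
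summand of $V$. Consider the quotient
\[
B=B_C[x_4,\dots,x_{t+3}]/(x_4^d,\dots,x_{t+3}^d)
\]
of $\bar S\otimes\Bbbk$ in which $x_{t+4},\dots,x_r$ are sent to zero. For
large $d$, evaluation $B_d\to\Bbbk^Z$ is onto, and its kernel is the image of
$V'\oplus V''$.

Put $u_1=x_0^d$ and $u_2=Gx_1^{d-b}$. Choose direct summands $U'\subseteq V'$
and $U''\subseteq V''$, with $u_2\in U'$, that have the same images in $B_d$ as
$V'$ and $V''$. Set
\[
i=n+\rank U'+\rank U''-2 .
\]
By varying $U'$ and $U''$, we obtain every $i$ with
\[
\dim B_d-2\ \le\ i\ \le\ N_d-t-\rank(S'/GS')_d+n-2 .
\]
We have $\dim B_d=O(d^{\,t+1})$ and $\rank(S'/GS')_d=O(d^{\,r-t-1})$. For a
suitable $c$, these values of $i$ therefore include all those in the statement.

\emph{A torsion cycle.} Homogenize each exterior factor of $\theta$ and of the
$\theta_f$ to degree $d$, so that these elements lie in $\bigwedge^nV$. Let
$\gamma$ and $\varepsilon$ generate the top exterior powers of $U'$ and $U''$.
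Define
\[
\zeta=(\tilde h\,\partial\theta)\wedge(G^{-1}\partial\gamma)\wedge
(\sigma\varepsilon).
\]
The first factor has coefficients in $\bar S$, because for large $d$ the
coefficients of $\partial\theta$ are divisible by a high power of $x_0$. The
second has coefficients in $\bar S$ because $U'\subseteq GS'$. Both are cycles,
as $x_0$ and $G$ are non-zero-divisors. The third is a cycle because
$\sigma V''=0$. The coefficients of $\zeta$ have degree
\[
(d+b+t)+(d-b)+t(d-1)=qd,
\]
so $\zeta$ is a cycle in $\bigwedge^iV\otimes\bar S_{qd}$.

By Lemma~\ref{lem:torsion},
$p^a\tilde h\,\partial\theta=\partial\bigl(\sum_f\tilde f\,\theta_f\bigr)$.
Each $\tilde f$ here is a polynomial, since $\deg f\le b$. Hence $p^a\zeta$ is
a boundary.

\emph{Non-vanishing.} It remains to show that $\zeta$ is not a boundary. We
prove this for its image in $\bigwedge V_\Bbbk\otimes B$, where
$V_\Bbbk=V\otimes\Bbbk$. Let $I$ be the kernel of $V_\Bbbk\to B_d$. The kernel
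of evaluation $V_\Bbbk\to\Bbbk^Z$ is $U'_\Bbbk+U''_\Bbbk+I$. Write it as
$U'_\Bbbk\oplus U''_\Bbbk\oplus I'$ with $I'\subseteq I$, and let
$\varepsilon'$ generate the top exterior power of $I'$. Then
$\partial\varepsilon'=0$. Since $\theta$ has non-zero image in
$\bigwedge^n(\Bbbk^Z)$, the element
\[
\Omega=\theta\wedge\gamma\wedge\varepsilon\wedge\varepsilon'
\]
generates the top exterior power of $V_\Bbbk$.

Put $\mu=\varepsilon'\wedge\langle u_1\rangle\wedge\langle u_2\rangle$. For
$\eta\in\bigwedge^iV_\Bbbk\otimes B$, define $\Phi(\eta)\in B$ by
$\eta\wedge\mu=\Phi(\eta)\,\Omega$. If $\eta=\partial\eta'$, then
$\eta'\wedge\mu=0$ for reasons of degree, so
$\eta\wedge\mu=\pm\eta'\wedge\partial\mu$. Thus $\Phi$ maps boundaries into the
ideal $(u_1,u_2)B$.

We compute $\Phi(\zeta)$ in $B[1/u_1u_2]$, which contains $B$ because $B$ is
free over the domain $B_C$. From $\gamma\wedge\langle u_2\rangle=0$ we get
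$\partial\gamma\wedge\langle u_2\rangle=\pm u_2\gamma$. Hence
\[
\zeta\wedge\mu=\pm\frac{\sigma\tilde hu_2}{G}\;
\partial\theta\wedge\langle u_1\rangle\wedge\gamma\wedge\varepsilon\wedge
\varepsilon' .
\]
The product
$\theta\wedge\langle u_1\rangle\wedge\gamma\wedge\varepsilon\wedge\varepsilon'$
is zero for reasons of degree. Apply $\sigma\partial$ to it, and use
$\sigma\,\partial\varepsilon=0$ and $\partial\varepsilon'=0$. This gives
\[
\zeta\wedge\mu=\frac{\sigma\tilde hu_2}{G}\Bigl(\pm u_1\Omega\pm
\theta\wedge\langle u_1\rangle\wedge\partial\gamma\wedge\varepsilon\wedge
\varepsilon'\Bigr).
\]
The coefficients of $\partial\gamma$ are divisible by $G$, so
\[
\frac{\Phi(\zeta)}{u_1u_2}\equiv\pm\frac{\sigma\tilde h}{G}
\pmod{B[1/u_1]}.
\]
If $\zeta$ were a boundary, then $\sigma\tilde h/G$ would lie in
$B[1/u_1]+B[1/u_2]$. The monomials in $x_4,\dots,x_{t+3}$ with exponents less
than $d$ form a basis of $B$ over $B_C$. Taking the coefficient of $\sigma$
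would contradict~\eqref{eq:cech}.
\end{proof}

\begin{corollary}\label{cor:BEY}
Both parts of Conjecture~\ref{conj:BEY} hold for every $r\geq3$. Moreover, let
$\mathcal P$ be any finite set of primes. In each of the rows $1,\dots,r-1$,
all but $O(d^{r-1})$ entries are strictly larger over $\FF_p$ than over $\QQ$,
for all $p\in\mathcal P$ at once.
\end{corollary}

\begin{proof}
For each $p\in\mathcal P$ and $2\le q\le r-1$, the range in
Theorem~\ref{thm:main}\eqref{thm:betti} omits $O(d^{r-1})$ values of $i$. The
theorem then gives the second assertion for rows $q$ and $q-1$. Since $N_d$
grows like $d^r/r!$, every prime of $\mathcal P$ is exceptional for $(r,d)$
once $d$ is large. As $\mathcal P$ is arbitrary, the number of exceptional
primes tends to infinity with $d$.
\end{proof}

For $r=1$ there are no exceptional primes, since the Eagon--Northcott complex
resolves the rational normal curve over $\ZZ$. Our argument does not decide the
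case $r=2$, because plane curves always lift, and it says nothing about the last
row $q=r$. It also gives no useful bound on the least $d$ for which a given
prime is exceptional.

\end{document}
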